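\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\proof}{\noindent\textbf{Proof. }}
\newcommand{\rems}{\noindent\textbf{Remarks. }}
\newcommand{\eop}{$\square$\medskip}
\def\Z{{\bf Z}}
\def\1{{\bf 1}}
\def\A{{\cal A}}
\def\GG{{\cal G}}
\def\RR{{\cal R}}
\def\eps{\varepsilon}

\title{{\bf On the connectivity of the random minimal directed spanning tree in three dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the directed edges of $\Z^3$ independent exponential weights. In a finite region, let each vertex choose an outgoing edge so that no cycle is formed and the total weight is as small as possible. We prove that the infinite-volume limit of this minimal directed spanning forest, also called the wired minimal spanning arborescence, is almost surely a single one-ended tree. Consequently, two independent loop-contracting random walks in three dimensions intersect infinitely often. The proof represents the branches of the forest as reversible self-avoiding chains of finite sets. If there were several trees, the branches would have to spread out much faster than a random walk. A renewal structure for crossings of slabs shows that they cannot.
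\end{abstract}

\section{Introduction}

A minimal directed spanning tree is the cheapest network in which every site drains, along a unique directed path, to a sink. In the random model of Bhatt and Roy \cite{BR} the edges must respect a partial order. No cycle can then arise, so each vertex simply takes its cheapest outgoing edge. This local description underlies the limit theory for the total length developed by Penrose and Wade \cite{PW}.

The basic large-scale question about a drainage network is whether all of its streams eventually merge. It has been answered for several models with a preferred direction of flow: typically there is one tree in dimensions two and three, and there are infinitely many in higher dimensions \cite{CT,GRS,GS}. In these models a stream makes steady progress in the preferred direction, and its transverse motion can be compared with a random walk.

Here we remove the order. The cheapest outgoing edges now form cycles, and the minimal tree solves a genuine optimization problem, which is handled by the contraction algorithm of Chu and Liu \cite{CL}, Edmonds \cite{Ed} and Bock \cite{Bo}. Ray and Sen \cite{RS} began the study of this tree on infinite graphs with random weights, under the name {\em minimal spanning arborescence}. They showed that, for exponential weights, its branches are generated by a walk that contracts its loops rather than erasing them. They constructed the infinite-volume limit on a class of transient trees. On nonamenable unimodular graphs they proved that the limit has infinitely many components, provided that the walk is transient. The local limit on the complete graph was found by Bagchi and Ray \cite{BaR}. These results do not cover lattices.

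There are two classical points of comparison. The uniform spanning forest of $\Z^d$ is connected if and only if $d\le4$, by a theorem of Pemantle \cite{Pe}. For the undirected minimal spanning forest, connectivity is a problem of Newman and Stein \cite{NS}. That forest is connected in the plane \cite{CCN} and has recently been shown to be disconnected in high dimensions \cite{MSF}; as far as we know, the case $d=3$ is open.

We settle the three-dimensional question for the directed problem with exponential weights: there is a single tree (Theorem \ref{main}). The difficulty is that the loop-contracting walk interacts strongly with its past, and no scaling limit or exponent is known for it in three dimensions. We therefore argue by contradiction. If distinct trees exist, then two branches can avoid each other. This forces a branch to travel distance $s$ in $O(s^{3/2})$ steps. It also makes the branch mixing, and thin enough to allow pieces of branches to be glued together. We use such gluings to show that the crossing probabilities of slabs are too small to support so fast a motion.

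Several tools come from elsewhere. The decomposition of slab crossings in Section \ref{secslab} follows Kesten's treatment of self-avoiding bridges \cite{Ke}. The combination of a last-exit decomposition with mass transport in Lemma \ref{l2} follows Halberstam and Hutchcroft \cite{HH}. Proposition \ref{valley} counts paths by the position of their minimum, as in the fluctuation theory of Sparre Andersen \cite{SA}. We also use results on uniform spanning forests from \cite{AHNR,BLPS,Hu}, stated in Section \ref{secH}.

\section{Definitions and main results}

We regard $\Z^3$ as a directed graph containing both orientations of each nearest-neighbour edge. The tail and head of an edge $e$ are $e^-$ and $e^+$. For $B\subset\Z^3$, let $\partial B$ be the set of edges with tail in $B$ and head outside $B$. The edges carry independent exponential weights of mean $1$.

Let $\Lambda\subset\Z^3$ be finite, and treat the vertices outside $\Lambda$ as sinks. A {\em directed spanning forest} on $\Lambda$ consists of one outgoing edge from each vertex of $\Lambda$, with no directed cycle. Let $\A_\Lambda$ be the almost surely unique such forest of least total weight.

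\begin{theorem}\label{main}
Almost surely, $\A_\Lambda$ converges edge by edge to a limit $\A$ as $\Lambda\uparrow\Z^3$, and $\A$ is a single tree with one end. That is, the directed paths from any two vertices merge, and each vertex lies on the paths from only finitely many others.
\end{theorem}

The {\em loop-contracting random walk} from $x$ is a process whose state is a sequence $(B_1,\ldots,B_k)$ of disjoint finite sets, initially $(\{x\})$. At each step an edge $e$ is chosen uniformly from $\partial B_k$. If $e^+$ has not been visited, the set $\{e^+\}$ is appended to the sequence. If $e^+\in B_j$, the sets $B_j,\ldots,B_k$ are replaced by their union.

\begin{corollary}\label{cor}
Two independent loop-contracting random walks on $\Z^3$, from any starting points, almost surely visit infinitely many common vertices.
\end{corollary}

\rems The substance of Theorem \ref{main} is connectivity. Convergence and the number of ends are dealt with in Section \ref{secblocks}, as preliminaries.

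The exponential law is needed for the reversibility property (\ref{w}). Unlike the undirected minimal tree, $\A_\Lambda$ has a law that depends on the weight distribution \cite{RS}, and we make no claim about other distributions.

We have not been able to decide the case of $\Z^4$. There the bound $O(s^{3/2})$ becomes a bound of diffusive order, and one would need to control logarithmic corrections.
\medskip

Section \ref{secblocks} describes $\A$ in terms of blocks and chains, and Section \ref{secslab} concerns crossings of slabs. In Section \ref{sectwo} we suppose that $\A$ is disconnected and study the resulting two-sided branch. The two gluing arguments are in Section \ref{secglue}, and the proof is finished in Section \ref{secproof}. The letters $c$ and $C$ denote positive finite constants that may change from line to line. The first coordinate of a vertex is called its {\em level}.

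\section{Blocks and chains}\label{secblocks}

\subsection{The contraction algorithm}

We recall the algorithm that produces $\A_\Lambda$; see Section 3 of \cite{RS}. It maintains a partition of $\Lambda$ into sets, each of which is either idle or points along an edge. Initially the sets are idle singletons. In one step, choose an idle set $B$, let $e(B)$ be the edge of $\partial B$ of least current weight, and subtract that weight from every edge of $\partial B$. The set $B$ now points along $e(B)$. If this creates a directed cycle of sets, replace them by their union, which is idle. Stop when no set is idle. Then $\A_\Lambda$ consists, for each final set $B$, of the edge $e(B)$ and a spanning tree of $B$ directed towards $e(B)^-$. This spanning tree is determined by the weights of the edges with tails in $B$.

Steps applied to different idle sets commute, so the sets produced do not depend on the order of the steps. Call a finite set $B$ a {\em block} if it is produced when $\Lambda=B$, and call $e(B)$ its {\em exit edge}. The sets produced in a general $\Lambda$ are exactly the blocks contained in $\Lambda$, since the steps that create $B$ involve only subsets of $B$ and may be performed first. Hence blocks are connected, and any two are nested or disjoint.

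Whether $B$ is a block, and if so its exit edge, depends only on the weights of edges with tails in $B$. When $B$ is created, the current weights on $\partial B$ are independent exponentials, by lack of memory. Thus there is a number $w(B)$ such that
\begin{equation}\label{w}
P[B\text{ is a block and }e(B)=e]=w(B)\qquad\text{for every }e\in\partial B.
\end{equation}

A {\em chain from $x$} is a sequence $\gamma=(B_1,e_1,\ldots,B_k,e_k)$ in which the $B_i$ are disjoint finite sets, $x\in B_1$, $e_i\in\partial B_i$, $e_i^+\in B_{i+1}$ for $i<k$, and $e_k^+$ lies in none of the $B_i$. We say that $\gamma$ {\em ends at} $e_k^+$. The {\em vertices} of $\gamma$ are those of the $B_i$, their number is its {\em volume}, and its {\em weight} is
\[
w(\gamma):=w(B_1)\cdots w(B_k).
\]
An {\em entrance edge} is an edge $e_0$ with head $x$ whose tail is not a vertex of $\gamma$. A chain with an entrance edge can be read backwards, with the roles of $e_0$ and $e_k$ exchanged. This operation, which we call {\em reversal}, preserves the weight. Infinite chains are defined in the same way.

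The {\em exploration from $x$} is the run of the algorithm in $\Z^3$ that starts with $\{x\}$ and always treats next the set just created or the new vertex just pointed to. By lack of memory it is a loop-contracting random walk. Each time it points to a new vertex, its current sets and their exit edges form a chain from $x$, and we say that it {\em passes through} this chain. It passes through exactly one chain of each volume.

Suppose the exploration enters a block $B$ for the first time. Every smaller block in $B$ has its exit edge inside $B$. So the exploration stays in $B$ until it has created $B$, and then leaves along $e(B)$. It follows that it passes through $\gamma$ if and only if each $B_i$ is a block with exit edge $e_i$. By (\ref{w}) and independence,
\begin{equation}\label{pass}
P[\text{the exploration from $x$ passes through }\gamma]=w(\gamma).
\end{equation}
In the same way, the probability that the algorithm in $\Lambda$ stops with a given partition and a given acyclic choice of exit edges is the product of $w(B)$ over the parts. This does not depend on the edges, which proves the following.

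\begin{lemma}\label{ust}
Given the final partition of $\Lambda$, the exit edges form a uniform spanning tree of the graph obtained by contracting each part, and $\Lambda^c$, to a point.
\end{lemma}

\subsection{Stabilization}

\begin{proposition}\label{finite}
Almost surely, each vertex lies in only finitely many blocks.
\end{proposition}
\proof
For $S\subset\Lambda$, put
\[
c_\Lambda(S):=\sum_{e\in\partial S}P[\text{the exploration from $e^+$ reaches $\Lambda^c$ before $S$}].
\]
Apply Lemma \ref{ust} to $\Lambda\setminus S$. By Wilson's algorithm, $c_\Lambda(S)$ is the expected effective conductance between $S$ and $\Lambda^c$ in a contraction of $\Z^3$. By Rayleigh's monotonicity principle \cite{LP} it is at least the capacity of $S$ in $\Z^3$, and so at least $c|S|^{1/3}$. On the other hand, (\ref{pass}) and reversal give
\[
c_\Lambda(S)=\sum_{e\in\partial\Lambda}P[\text{the exploration from $e^-$ reaches $S$ before $\Lambda^c$}].
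\]
Let $E_S$ be the event that $S$ is the smallest block containing $0$ that has at least $L$ vertices. These events are disjoint. Each $E_S$ depends only on edges with tails in $S$, so it is independent of the events in the last display. On $E_S$, an exploration that reaches $S$ visits $0$ before it leaves $S$. Therefore
\[
\sum_{S\subset\Lambda}P[E_S]\,c_\Lambda(S)\le c_\Lambda(\{0\})\le6.
\]
Letting $\Lambda\uparrow\Z^3$, we see that $0$ lies in a block of size at least $L$ with probability at most $CL^{-1/3}$. \eop

Thus the maximal blocks partition $\Z^3$. The edge leaving $x$ in $\A_\Lambda$ no longer changes once $\Lambda$ contains the maximal block of $x$, so the limit $\A$ exists.

Starting from the maximal block of $x$ and following exit edges gives an infinite chain $\Gamma_x$ of maximal blocks, which we call the {\em branch} from $x$. The exploration from $x$ visits exactly the vertices of $\Gamma_x$, one block after another. Two vertices are in the same component of $\A$ if and only if their branches meet.

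Let $\gamma$ be a chain from $x$ ending at $y$. The branch $\Gamma_x$ begins with $\gamma$ precisely when the exploration from $x$ passes through $\gamma$ and the exploration from $y$ avoids $\gamma$. Hence
\begin{equation}\label{markov}
P[\Gamma_x\text{ begins with }\gamma,\ \Gamma_y\in\cdot\,]
=w(\gamma)\,P[\Gamma_y\text{ avoids }\gamma,\ \Gamma_y\in\cdot\,].
\end{equation}
An exploration reads only the weights of edges whose tails it visits. Consequently, given one or two branches, the weights with tails elsewhere are still independent exponentials. Also, on the event that they are disjoint, two branches have the same joint law as two independent branches.

\subsection{The contracted graph}\label{secH}

Let $H$ be the multigraph obtained from $\Z^3$ by contracting each maximal block to a point. It is locally finite, and it is transient by Rayleigh's principle. We use three known facts about the wired uniform spanning forest (WUSF).
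\begin{itemize}
\item[(a)] On a transient graph, the WUSF is generated by Wilson's algorithm rooted at infinity: one runs simple random walks from the vertices in any order, stops each if it hits the forest already built, and adds its loop-erasure \cite{BLPS}.
\item[(b)] On a transient unimodular random rooted graph of finite expected degree, every component of the WUSF almost surely has one end \cite{Hu}.
\item[(c)] On a unimodular random rooted graph of finite expected degree, the WUSF almost surely is connected or has infinitely many components \cite{AHNR}.
\end{itemize}

\begin{proposition}\label{wusf}
Given the partition into maximal blocks, their exit edges form the WUSF of $H$, oriented as in {\rm (a)}. Every component of $\A$ has one end. Either $\A$ is almost surely connected, or it almost surely has infinitely many components.
\end{proposition}
\proof
Let $B(0)$ be the maximal block of $0$. If we root $H$ at $B(0)$ and bias by $1/|B(0)|$, the mass transport principle in $\Z^3$ shows that $H$ is unimodular. Its expected degree is finite because $|\partial B|\le6|B|$.

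Fix a finite set of vertices of $H$. For large $\Lambda$ these are parts of the final partition of $\Lambda$. Wiring together all the other parts stochastically decreases the uniform spanning tree on the remaining edges (\cite{LP}, Chapters 4 and 10). So by Lemma \ref{ust}, in the limit, the conditional law of the unoriented exit edges dominates the WUSF of $H$. Both forests can be oriented, invariantly in law, with one edge leaving each block. By mass transport, both therefore have $E[1/|B(0)|]$ edges per site of $\Z^3$. Hence the two laws are equal.

By (b), the orientation is determined by the unoriented forest. Since blocks are finite, the statements about $\A$ follow from (b), (c) and the ergodicity of the weights. \eop

\section{Crossing a slab}\label{secslab}

An exploration leaves any slab of levels almost surely. Indeed, as long as it stays inside, it keeps setting records in the other two coordinates. After each record it has a fixed chance of leaving along a straight line of unvisited vertices.

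Let $\beta_n$ be the probability that the exploration from $0$ reaches level $n$ before level $-1$. Thus $\beta_0=1$ and $\beta_n$ is nonincreasing. Set
\[
U(s):=\beta_0+\cdots+\beta_{s-1}.
\]
A {\em bridge of span $n$} is a chain from $0$ that lies in levels $0,\ldots,n-1$ and ends at level $n$. By (\ref{pass}), these bridges have total weight $\beta_n$.

A chain has a {\em break} at level $j$ if one of its edges $e_i$ goes from level $j-1$ to level $j$, all earlier sets lie below level $j$, and all later sets lie at or above level $j$. Weights factorize at a break. In particular, the bridges of span $n$ with a break at level $j$ have total weight $\beta_j\beta_{n-j}$.

\begin{lemma}\label{slabvol}
The expected number of vertices visited by the exploration from $0$ before it leaves the slab of levels $0,\ldots,k-1$ is at most $7k$.
\end{lemma}
\proof
The expected number of such vertices other than $0$ is the total weight of the chains from $0$ that lie in the slab and end in it. Give such a chain the entrance edge from $(-1,0,0)$ and reverse it. Then translate it, without changing levels, so that it starts on the first coordinate axis. The result is a chain from one of $k$ vertices that leaves the slab through the bottom. Each such chain arises at most $6$ times, and those from a given vertex have total weight at most $1$. \eop

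Let $\pi(s,r)$ be the probability that the exploration from $0$ reaches level $r$ before level $-s$.

\begin{lemma}\label{ruin}
For $1\le s\le r$ we have $\pi(s,r)\ge s\beta_r/(2U(s))$.
\end{lemma}
\proof
Let $\rho_j$ be the total weight of the chains from $0$ that lie strictly between levels $-s$ and $j$, end at level $j$, and have no break at levels $1,\ldots,j-1$. Splitting at the first break at a positive level gives
\[
\pi(s,k)=\sum_{j=1}^k\rho_j\beta_{k-j}.
\]
By symmetry, $\pi(s,k)\ge1/2$ for $k\le s$. Summing over these $k$ gives $s/2\le U(s)\sum_{j\le s}\rho_j$. Finally, $\pi(s,r)\ge\beta_r\sum_{j\le s}\rho_j$. \eop

\section{The two-sided branch}\label{sectwo}

{\em In this section and the next we suppose that $\A$ is almost surely disconnected.} By Proposition \ref{wusf} it then has infinitely many components. For a neighbour $a$ of $0$, put
\[
q:=P[\Gamma_0\text{ and }\Gamma_a\text{ are disjoint}]>0.
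\]
Choose $a$ uniformly from the six neighbours, and condition on this event. Write $\nu$ for the resulting probability measure and $E_\nu$ for its expectation. Joining the reversal of $\Gamma_a$ to $\Gamma_0$ by the edge $e_0=(a,0)$ gives a two-sided chain
\[
W=(\ldots,B_0,e_0,B_1,e_1,\ldots).
\]
We call $\Gamma_0=(B_1,e_1,\ldots)$ the {\em future} and $(a,\Gamma_a)$ the {\em past}. Put $x_i:=e_i^+$, and let $S_i$ be the level of $x_i$.

The shift $\theta$ lowers all indices by one and translates $x_1$ to the origin. It acts on one-sided chains in the same way, deleting the first set and edge. Once $(e_0,B_1,e_1)$ is fixed, (\ref{markov}) shows that $6q\nu$ is $w(B_1)$ times the law of two independent branches from $e_0^-$ and $e_1^+$, restricted to the event that they avoid each other and $B_1$. This description does not distinguish $e_0$ from $e_1$. So the law of $W$ is invariant under $\theta$, as well as under reversal and lattice symmetries.

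\subsection{Ergodicity and mixing}

\begin{lemma}\label{erg}
If $\psi$ is bounded and $\psi(\Gamma_0)=\psi(\theta\Gamma_0)$ $P$-almost surely, then $\psi(\Gamma_0)$ is $P$-almost surely constant. Moreover, $W$ is ergodic under $\nu$.
\end{lemma}
\proof
Extend $\psi$ to chains from other vertices by translation. Almost surely, $\psi(\Gamma_x)$ depends only on the component of $x$.

Under $\nu$, the variable $\psi(\Gamma_0)$ is shift-invariant. Approximate it by functions of finitely many terms of $W$, and take their ergodic averages in the backward direction. This gives a function $\psi^*$ of one-sided chains, unchanged by translations and by deleting initial terms, such that $\psi(\Gamma_0)=\psi^*(\Gamma_a)$ $\nu$-almost surely. In other words, $P$-almost surely,
\begin{equation}\label{tied}
\psi(\Gamma_y)=\psi^*(\Gamma_x)\quad\text{if $\Gamma_x$ and $\Gamma_y$ are disjoint},
\end{equation}
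whenever $x$ and $y$ are neighbours.

We extend (\ref{tied}) to all $x,y$. Condition on $\Gamma_x$. Call a vertex $z$ off $\Gamma_x$ {\em exceptional} if, with positive conditional probability, $\Gamma_z$ avoids $\Gamma_x$ and $\psi(\Gamma_z)\ne\psi^*(\Gamma_x)$. Then any neighbour $z'$ of $z$ that is off $\Gamma_x$ is also exceptional. Indeed, if $z'$ lies on $\Gamma_z$ then $\Gamma_{z'}$ is a tail of $\Gamma_z$. If it does not, then with conditional probability $1/6$ the cheapest edge from $z'$ leads to $z$, and $\Gamma_z$ is a tail of $\Gamma_{z'}$. So if there is an exceptional vertex, there is one adjacent to some vertex $u$ of $\Gamma_x$. Since $\Gamma_u$ is a tail of $\Gamma_x$, this has probability zero by the case of neighbours.

Given two components of $\A$, there is a third, so (\ref{tied}) shows that $\psi$ takes the same value on both. This common value is a translation-invariant function of the weights, hence constant. Finally, by forward ergodic averages, any bounded invariant function of $W$ is $\nu$-almost surely equal to an invariant function of the future. \eop

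\begin{lemma}\label{mix}
Let $\phi_k$ be uniformly bounded functions of the future such that $\phi_k-\phi_k\circ\theta\to0$ in $\nu$-probability. Then
\[
E_\nu\big|E_\nu[\phi_k\mid\text{\rm past}]-E_\nu\phi_k\big|\to0.
\]
If $\phi_k-\phi_k\circ\theta\to0$ in $P$-probability, then also $E_\nu\phi_k-E\phi_k\to0$.
\end{lemma}
\proof
Any weak limit point of $\phi_k-E_\nu\phi_k$ in $L^2(\nu)$ is shift-invariant with mean zero. So this sequence tends weakly to zero. The conditional law of the future given the past is almost surely absolutely continuous with respect to the law of the future. Hence the conditional expectations tend to zero almost surely, and they are bounded.

For the last claim, (\ref{markov}) shows that composition with $\theta$ preserves weak convergence of bounded sequences in $L^2(P)$, on each event that fixes $(B_1,e_1)$. So $\phi_k-E\phi_k\to0$ weakly in $L^2(P)$, by Lemma \ref{erg}. The law of the future under $\nu$ has density at most $1/q$ with respect to $P$, and the claim follows. \eop

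By stationarity and reversal, Lemma \ref{mix} applies at any index and in either direction. Let $\xi_n$ be the highest level in $B_1\cup\cdots\cup B_n$. For $n\ge2$, applying $\theta$ changes $S_n$ and $\xi_n$ by at most $2|B_1|+|B_{n+1}|$. So the lemma applies to bounded Lipschitz functions of $S_n/s$ or of $(\xi_n-h)/s$ as $s\to\infty$, however $n$ and $h$ depend on $s$.

\begin{lemma}\label{meanvol}
The mean volume $\mu:=E_\nu|B_1|$ is finite.
\end{lemma}
\proof
Let $N_V$ be the number of initial segments of $\Gamma_0$ of volume at most $V$. By (\ref{markov}), $EN_V$ is the sum over chains $\gamma$ from $0$ of volume at most $V$ of $w(\gamma)$ times the probability that a branch from the end of $\gamma$ avoids $\gamma$. Each $\gamma$ has at most six entrance edges, so reversal gives
\[
EN_V\ge\frac16\sum_a\sum_\gamma w(\gamma)\,P[\Gamma_a\text{ avoids }\gamma]\ge qV.
\]
The last step holds because the exploration from $0$ passes through one chain of each volume, and the vertices of that chain lie on $\Gamma_0$.

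If $\mu=\infty$, then $N_V/V\to0$ $\nu$-almost surely, and so $P$-almost surely by Lemma \ref{erg}. Since $N_V\le V$, this is a contradiction. \eop

\subsection{Thinness}

By the {\em segment} $(i,j]$ of $W$ we mean the chain $(B_{i+1},e_{i+1},\ldots,B_j,e_j)$, translated so that it starts from $0$.

\begin{lemma}\label{l2}
There is a set $\GG$ of finite chains from $0$ such that
\[
g(y):=\sum_{\gamma\in\GG\text{ ending at }y}w(\gamma)
\]
is square-summable over $y\in\Z^3$. There is also a stationary set of indices of $W$, called {\em good}, such that $\nu[0\text{ is good}]\ge0.99$ and the segment $(i,j]$ is in $\GG$ whenever $i<j$ are good.
\end{lemma}
\proof
Let $G(A,B)$ be the expected number of visits to $B$ by simple random walk on $H$ started at $A$, divided by the degree of $B$. This function is symmetric. Given $W$, the other maximal blocks are determined by independent weights off $W$. So the pair $(W,H)$ is stationary under $\nu$.

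Let $\eta_j$ be the degree of $B_j$ times the probability that the walk from $B_j$ never returns to $W$. Decomposing at the last visit to $W$ gives $\sum_jG(B_0,B_j)\eta_j\le1$. Hence, by stationarity,
\[
E_\nu\Big[\eta_0\sum_{j\in\Z}G(B_0,B_j)\Big]\le1.
\]
Almost surely some $\eta_i$ is positive. Otherwise every walk would hit $W$, and Wilson's algorithm started from the blocks of $0$ and $a$ would produce only two components. For this $i$, the sum $\sum_jG(B_i,B_j)$ is finite. The functions $G(B_i,\cdot)$ and $G(B_1,\cdot)$ are comparable, since $H$ is connected. Thus the events
\[
A_M:=\Big\{\sum_{j\ge1}G(B_1,B_j)\le M\Big\},
\]
which depend only on $H$ and $\Gamma_0$, satisfy $\nu[A_M]\to1$ as $M\to\infty$.

Return to the measure $P$. For an edge $e$, let $p_H(e)$ be the conditional probability, given $H$, that $A_M$ occurs and $e$ is one of the edges $e_j$ of $\Gamma_0$. By Proposition \ref{wusf}, $\Gamma_0$ is a loop-erased random walk on $H$. So $p_H(e)\le G(B_1,B)$, where $B$ is the maximal block containing $e^-$. Therefore
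\[
\sum_ep_H(e)^2\le E\Big[\1_{A_M}\sum_{j\ge1}G(B_1,B_j)\,\Big|\,H\Big]\le M.
\]
Define $\GG$ to consist of the chains $\gamma$ with
\[
P[A_M,\ \Gamma_0\text{ begins with }\gamma]\ge w(\gamma)/M^2.
\]
Then $g(y)\le M^2\sum_{e^+=y}Ep_H(e)$, which is square-summable by Jensen's inequality.

Call the index $0$ good if the following two conditions hold, and define other good indices by shifting.
\begin{itemize}
\item[(i)] For every initial segment $\gamma$ of the future, $P[A_M\mid\Gamma_0\text{ begins with }\gamma]\ge1/M$.
\item[(ii)] An independent branch from $0$ avoids the past with probability at least $1/M$.
\end{itemize}
By (\ref{markov}), condition (i) at $i$ and condition (ii) at $j$ put the segment $(i,j]$ in $\GG$.

It remains to choose $M$. The probability in (ii) is $\nu$-almost surely positive. Also, $\nu$-almost surely, $P[A_M\mid\Gamma_0]>0$ for some $M$. The probabilities in (i) then form a martingale with a positive limit, so their infimum is positive. Hence $\nu[0\text{ is good}]\to1$ as $M\to\infty$. \eop

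The next lemma says that the distant part of a branch is unlikely to meet a given set of comparable volume, whatever its shape. The letter $L$ will range over powers of $2$.

\begin{lemma}\label{avoid}
There are numbers $\eps_L$ with $\sum_L\eps_L<\infty$, and sets $\RR_m$ of infinite chains from $0$ with $\nu[\Gamma_0\in\RR_m]\ge0.9$ for large $m$, such that the following hold for all $L>m/8$.
\begin{itemize}
\item[(i)] The first $8L$ blocks of any chain in $\RR_m$ have total volume at most $16\mu L$.
\item[(ii)] For every finite $F\subset\Z^3$,
\[
P[\Gamma_0\in\RR_m,\ B_j\cap F\ne\emptyset\text{ for some }4L<j\le8L]\le\eps_L|F|/L.
\]
\end{itemize}
\end{lemma}
\proof
Let $\RR_m$ consist of the chains which, for every $L>m/8$, satisfy (i) and have at least $L^2/4$ pairs $(i,j)$ with $L<i\le2L$, $3L<j\le4L$ and both segments $(0,i]$ and $(i,j]$ in $\GG$. By Lemmas \ref{meanvol} and \ref{l2} and the ergodic theorem, $\nu[\Gamma_0\in\RR_m]\ge0.9$ for large $m$.

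Let $g_L$ be the contribution to $g$ from chains with more than $L$ and at most $3L$ sets. Then $\sum_Lg_L\le2g$, so $\sum_L\|g_L\|_2^2<\infty$.

Count the pairs $(i,j)$, and apply (\ref{markov}) at $i$ and $j$, dropping the avoidance constraints. This bounds the probability in (ii) by
\[
\frac4{L^2}\sum_{z\in F}\sum_y(g_L*g_L)(y)\,P[z-y\in Z],
\]
where $Z$ is the set of the first $\lfloor16\mu L\rfloor$ vertices visited by the exploration from $0$. Since $g_L*g_L\le\|g_L\|_2^2$, we may take $\eps_L=64\mu\|g_L\|_2^2$. \eop

\subsection{The time scale}

Fix $\delta:=1/100$, and for integers $s\ge1$ define
\[
\tau(s):=\min\{n:\nu[|S_n|\ge s]\ge\delta\}.
\]
This is nondecreasing and tends to infinity.

\begin{lemma}\label{tauup}
We have $\tau(s)\le Cs^{3/2}$. Also, there is a constant $C$ such that for each integer $K\ge1$,
\begin{equation}\label{diff}
\tau(Ks)\le CK^2\tau(s)\qquad\text{for all sufficiently large }s.
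\end{equation}
\end{lemma}
\proof
If $1\le n<\tau(s)$, then with $\nu$-probability at least $0.95$ the indices $0$ and $n$ are good and $x_n$ lies in $Q:=(-s,s)^3$. The future begins with a given $\gamma$ with $\nu$-probability at most $w(\gamma)/q$. Summing over $n$ and using the Cauchy--Schwarz inequality,
\[
0.95\,(\tau(s)-1)\le q^{-1}\sum_{y\in Q}g(y)\le Cs^{3/2}.
\]

For (\ref{diff}), put $n=\tau(s)$ and fix $N$. Let $\Sigma$ be a sum of $N$ independent copies of $S_n/s$. By Lemma \ref{mix}, the characteristic functions of $S_{Nn}/s$ and $\Sigma$ differ by a quantity that tends to zero pointwise as $s\to\infty$.

The law of $S_n/s$ is symmetric, so it gives mass at most $1-\delta/2$ to each interval of length $1$. The Kolmogorov--Rogozin inequality \cite{Ro} states that $\Sigma$ then lies in any given interval of length $K$ with probability at most $CK/\sqrt{N\delta}$. The function $f(x)=(K\sin(x/K)/x)^2$ has an integrable Fourier transform, exceeds $1/2$ on $[-K,K]$, and is at most $\min(1,K^2/x^2)$. Hence
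\[
\nu[|S_{Nn}|<Ks]\le2Ef(\Sigma)+o(1)\le CK/\sqrt N+o(1).
\]
This is less than $1/2$ for large $s$ if $N$ is a suitable constant multiple of $K^2$. \eop

\begin{lemma}\label{range}
As $n\to\infty$, uniformly in $k,r\ge1$, the $\nu$-probability that $B_1\cup\cdots\cup B_n$ contains a vertex whose level has absolute value at least $r$ is at most
\[
C(n\beta_k+k)/r+o(1).
\]
Consequently $\tau(s)\ge cs^2/U(s)$ for large $s$.
\end{lemma}
\proof
With $\nu$-probability $1-o(1)$, these blocks have volume at most $V:=2\mu n$. Suppose that this is so, and that they reach level $r$. Then for each $j\in[1,r]$ the exploration from $0$ passes through a chain of volume at most $V$ that lies below level $j$, ends at level $j$, and has the entrance edge $(a,0)$.

Reverse this chain, reflect the levels, and translate it to start from $0$. This is an injection, from the triples consisting of $a$, $j$ and the chain, into the chains from $0$ that lie in nonnegative levels and have volume at most $V$. The latter chains of volume $v$ have total weight at most $\beta_k$ plus the probability that the exploration visits $v$ vertices before leaving levels $0,\ldots,k-1$. Summing over $v$ and using Lemma \ref{slabvol}, their total weight is at most $V\beta_k+7k$. This gives the first claim, by symmetry.

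For the second, take $r=s$, $n=\tau(s)+1$ and $k=\lceil\eps s\rceil$ with $\eps$ a small constant. The probability is at least $\delta$, so $n\beta_k\ge cs$. Finally, $k\beta_k\le U(s)$. \eop

\section{Two comparisons between scales}\label{secglue}

The quantity that we shall follow from one scale to the next is
\[
\Psi(s):=\tau(s)\,\big(U(s)/s\big)^2.
\]
Lemmas \ref{tauup} and \ref{range} show that, for large $s$,
\begin{equation}\label{lower}
U(s)\ge c\sqrt s\qquad\text{and}\qquad\Psi(s)\ge cU(s)\ge c\sqrt s.
\end{equation}

Nothing is known in advance about the regularity of $\beta$, so we work at selected scales. Call $r$ a {\em record} if $j^{19/20}\beta_j\le r^{19/20}\beta_r$ for all $1\le j\le r$. By (\ref{lower}) there are infinitely many records. If $r$ is a record and $1\le j\le r$, then
\begin{equation}\label{rec}
\beta_r\le\beta_j\le(r/j)^{19/20}\beta_r,\qquad
j\beta_r\le U(j)\le Cr\beta_r(j/r)^{1/20}.
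\end{equation}
In particular, $\Psi(r)\le C\tau(r)\beta_r^2$.

One may think of $r/\beta_r$ as the time taken by a bridge to cross a slab of width $r$. Our first comparison is useful when $\tau(r)$ is not much larger than this, and our second when it is much larger.

\subsection{Valleys}

\begin{proposition}\label{valley}
There is a constant $C$ such that, for each $K\ge2$ and all sufficiently large records $r$,
\[
r\beta_r\le C\Psi(s),\qquad\text{where }s=\lfloor r/K\rfloor.
\]
\end{proposition}
\proof
The constants below do not depend on $K$, and $o(1)$ refers to $r\to\infty$ with $K$ fixed. Put $m:=\tau(4s)$, so that $m\le C\tau(s)$ by (\ref{diff}).

Let $\eps$ be a small constant and $k=\lceil\eps r\rceil$. If $m\beta_k\ge\eps r$, then (\ref{rec}) gives $m\ge cr/\beta_r$. In that case $\Psi(s)\ge\tau(s)\beta_r^2\ge cr\beta_r$, as required. So suppose that $m\beta_k<\eps r$.

Let $D$ be the event that
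\[
S_m\le-3s,\qquad S_{2m}-S_m\ge3s,
\]
and all levels in $B_1,\ldots,B_{2m+1}$ are less than $r/10$ in absolute value. By Lemma \ref{mix}, the two displayed inequalities hold with probability at least $\delta^2/4-o(1)$. By Lemma \ref{range}, we can choose $\eps$ so that $\nu[D]\ge\delta^2/8$ for large $r$.

Let $\phi(\Gamma)$ be the conditional probability, given $\Gamma_0=\Gamma$, that the exploration from $0$ reaches level $r'$ before level $-s'$, averaged over the integers $s\le s'<2s$ and $r/2<r'\le r$. Extend $\phi$ to other starting points by translation. After leaving $B_1$, the exploration continues as the exploration from $x_1$. So the averaging ensures that $\phi-\phi\circ\theta\to0$ in $P$-probability. By Lemma \ref{ruin} and (\ref{rec}),
\[
E\phi\ge\frac{s\beta_r}{2U(s)}\ge\frac cK.
\]
Applying Lemma \ref{mix} forwards at index $2m$ and backwards at index $0$, we get for large $r$
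\begin{equation}\label{vlow}
E_\nu\big[\phi(\Gamma_a)\,\1_D\,\phi(\theta^{2m}\Gamma_0)\big]\ge c\,\big(s\beta_r/U(s)\big)^2.
\end{equation}

Given $W$, the explorations from $a$ and from $x_{2m}$ are independent. So the left side of (\ref{vlow}) is at most the probability that $D$ occurs and both explorations climb by $r/2$ before falling by $2s$. On this event, fix an integer $R\in[r/5,r/3]$. Let $\sigma^-$ and $\sigma^+$ be the chains through which the two explorations pass on first reaching level $R$. Join the reversal of $\sigma^-$, the segment $(0,2m]$ and $\sigma^+$. The resulting chain enters from level $R$, lies below level $R$, descends at least to level $0$, and ends at level $R$. Its lowest level is attained only in the middle segment. By (\ref{w}), any given outcome of $a$ and the three pieces has $\nu$-probability at most $1/(6q)$ times the weight of the joined chain.

Reflect and translate the joined chain so that it starts from $0$ and lies in nonnegative levels. It then visits level $\lceil r/6\rceil$ and ends at level $-1$. Such chains have total weight at most $\beta_{\lceil r/6\rceil}\le C\beta_r$. Each of them arises at most $2m$ times, even as $R$ varies. Indeed, $R$, $a$ and the three pieces are determined by the position of $e_0$ in the chain, and $e_0$ is one of the $2m$ edges preceding the first set that attains the extreme level. Summing over $R$, we obtain
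\[
cr\big(s\beta_r/U(s)\big)^2\le Cm\beta_r.
\]
Since $m\le C\tau(s)$, this is the assertion. \eop

\subsection{Inserting a bridge}

\begin{proposition}\label{insert}
There is a constant $C$ with the following property. Let $r$ be a sufficiently large record, and let $s$ be the largest integer with $\tau(s)\le r/\beta_r$. If $s\le r/4$, then $\Psi(r)\le C\Psi(s)$.
\end{proposition}
\proof
Note that $s\to\infty$ as $r\to\infty$. Put
\[
n:=r/\beta_r,\qquad m:=\tau(2s),\qquad J:=\lfloor r/20\rfloor,\qquad N:=\lfloor\tau(J)/2\rfloor.
\]
By (\ref{diff}), we have $n<m\le C\tau(s)\le Cn$ and $\tau(r)\le CN$. We shall construct many two-sided chains that climb by $r/2$ within $O(m)$ steps, but are otherwise calm for $N$ steps in each direction. Such climbs must be well separated along $W$, and this will bound $N$.

\medskip\noindent{\em Step 1: calm chains.}
Call an infinite chain from $0$ {\em calm} if, for each $1\le b\le N$, more than three quarters of the indices $t\in[0,b)$ satisfy $|S_t|<2J$. We claim that
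\begin{equation}\label{calm}
\nu[\Gamma_0\text{ is calm}]\ge1-8\delta.
\end{equation}
Let $I:=\{t\in[0,2N):|S_t|\ge J\}$, so that $E_\nu|I|\le2\delta N$. Suppose that $i\in[0,N)$ and $\theta^i\Gamma_0$ is not calm. Then $i$ is the left end of an interval in $[0,2N)$ of which at least a quarter lies in $I$; if $i\in I$, take the interval $\{i\}$. Choosing such intervals greedily from the left shows that there are at most $4|I|$ of these $i$. Stationarity gives (\ref{calm}).

\medskip\noindent{\em Step 2: ramps.}
Let $h\ge0$ be an integer median of $\xi_m$ under $\nu$. A {\em ramp} is a triple $(a,\Gamma,\sigma)$ with the following properties.
\begin{itemize}
\item The vertex $a$ is a neighbour of $0$, and $\Gamma$ is an infinite chain from $a$. When translated to start from $0$, the chain $\Gamma$ is calm, lies in $\RR_m$, and has $\xi_m\le h$.
\item The finite chain $\sigma$ from $0$ is disjoint from $\Gamma$ and has volume at most $4\mu m$. For some $k\in[h+2,h+s]$, it lies below level $k$ and ends at level $k$.
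\end{itemize}
Thus the first $m$ blocks of $\Gamma$, as well as $\sigma$, lie below level $k$. We measure ramps by counting measure on $a$, the law of $\Gamma_a$ on $\Gamma$, and the weight $w(\sigma)$. For each $k$ the chains $\sigma$ have total weight at most $1$, so the total mass is at most $6s$.

The total mass is also at least $cs$. By reversal, Lemma \ref{avoid} and (\ref{calm}), the past of $W$ meets the conditions on $\Gamma$ with probability at least $0.3$. Apply Lemma \ref{mix} at the indices $m$ and $0$. With probability at least $0.3\,\delta/4-o(1)$, we have in addition
\[
S_m\ge3s/2\qquad\text{and}\qquad\xi_m\circ\theta^m\ge h-s/2.
\]
The first $2m$ blocks of the future then reach level $h+s$. Outside an event of probability $o(1)$, they have volume at most $4\mu m$. So for every $k\in[h+2,h+s]$ the exploration from $0$ passes through a suitable $\sigma$, and the claim follows from (\ref{pass}).

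\medskip\noindent{\em Step 3: bridges.}
Call a bridge {\em admissible} if its span $j$ lies in $[r/2,r]$, its volume is at most $28n$, and it has at most $C_1U(s)$ breaks at the levels in $[1,s]\cup[j-s,j-1]$.

For each such $j$, the total weight $\beta_j$ lies between $\beta_r$ and $C\beta_r$. By Lemma \ref{slabvol}, the bridges of volume greater than $28n$ have weight at most $7r/(28n)=\beta_r/4$. The weighted number of breaks at the stated levels is
\[
2\sum_{i=1}^s\beta_i\beta_{j-i}\le CU(s)\beta_r,
\]
by (\ref{rec}). So for a suitable constant $C_1$, the admissible bridges have total weight between $cr\beta_r$ and $Cr\beta_r$.

\medskip\noindent{\em Step 4: gluing.}
Take a ramp $(a,\Gamma,\sigma)$, an admissible bridge $\zeta$, and a second ramp $(a',\Gamma',\sigma')$. Translate $\zeta$ so that it starts at the end of $\sigma$. Reflect the levels of the second ramp, and translate it so that the last edge of $\sigma'$ is the reverse of the last edge of $\zeta$. These configurations have total mass at least $cs^2r\beta_r$. We show that in almost all of them the five chains are disjoint.

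The chain $\sigma$ and the first $m$ blocks of $\Gamma$ lie below the slab occupied by $\zeta$. The chain $\sigma'$ and the first $m$ blocks of $\Gamma'$ lie above it. So any intersection involves a block of $\Gamma$ or $\Gamma'$ with index greater than $m$. Choose $L>m/8$ so that the largest index involved lies in $(4L,8L]$, and suppose that this index belongs to $\Gamma$. The corresponding block then meets the set $F$ formed by $\zeta$, $\sigma'$ and the first $8L$ blocks of $\Gamma'$. By Lemma \ref{avoid}(i), $|F|\le CL$.

Integrate first over $\Gamma$, keeping only the condition that it lies in $\RR_m$, and use Lemma \ref{avoid}(ii). The case where the index belongs to $\Gamma'$ is the same. The configurations with an intersection therefore have mass at most
\[
Cs^2r\beta_r\sum_{L>m/8}\eps_L=o(s^2r\beta_r).
\]

In a configuration without intersections, the reversal of $\Gamma$, followed by $\sigma$, $\zeta$, the reversal of $\sigma'$, and $\Gamma'$, is a two-sided chain. Define a {\em marking} of $W$ to be a representation of a shift of $W$ in this form. It {\em starts} at the index $i$ of the edge between $\Gamma$ and $\sigma$, and {\em finishes} at the index $i'$ of the edge between $\sigma'$ and $\Gamma'$. Every marking satisfies
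\begin{equation}\label{climb}
i'-i\le Cm\qquad\text{and}\qquad S_{i'}-S_i\ge r/2.
\end{equation}
By (\ref{markov}) and the definition of $\nu$, the mass of the configurations without intersections is $6q$ times the expected number of markings starting at $0$. Hence
\begin{equation}\label{many}
E_\nu[\text{number of markings starting at }0]\ge cs^2r\beta_r.
\end{equation}

\medskip\noindent{\em Step 5: counting markings.}
Suppose that one marking starts at $i$ and finishes at $i'$, and another starts at $u$, where $i'\le u\le i+N/2$. The chain going forwards from $i'$ and the chain going backwards from $u$ are both calm. So some $t\in[i',u]$ has $S_t$ within $2J+2$ of both $S_{i'}$ and $S_u$.

The chains going backwards from $i$ and from $u$ are also both calm, and the intervals $(i-N,i]$ and $(u-N,u]$ share at least $N/2$ indices. So for some shared index $t$, the level $S_t$ is within $2J+2$ of both $S_i$ and $S_u$. Together these give $S_{i'}-S_i\le8J+8<r/2$, contrary to (\ref{climb}).

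Now consider the markings that start in a given interval of $\lfloor N/2\rfloor$ indices. By what we have just shown, they all start within $Cm$ of the earliest one. So there are at most $Cm^2$ possible pairs $(i,i')$.

For a fixed pair, a marking is determined by the bottom and top levels of its bridge. Each of these is confined to fewer than $s$ consecutive values. Take a marking with the lowest bottom level. Every other bottom level is a break of its bridge, so there are at most $1+C_1U(s)$ bottom levels. The same holds for top levels. Hence at most $Cm^2U(s)^2$ markings start in the interval.

Comparing with (\ref{many}) and using stationarity, we get $Ns^2r\beta_r\le Cm^2U(s)^2$. Therefore
\[
\Psi(r)\le CN\beta_r^2\le C\,\frac{m^2}n\Big(\frac{U(s)}s\Big)^2\le C\Psi(s).\qquad\square
\]

\section{Proof of Theorem \ref{main}}\label{secproof}

By Propositions \ref{finite} and \ref{wusf}, it remains only to rule out that $\A$ is almost surely disconnected. Suppose that it is. We show that $\Psi(r)=O(r^{1/4})$ along the records, which contradicts (\ref{lower}).

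Iterating (\ref{diff}) with one large value of $K$ gives
\begin{equation}\label{iter}
\tau(r)\le C(r/s)^{41/20}\tau(s)\qquad(r\ge s,\ s\text{ large}).
\end{equation}
Let $s$ be large, and let $r'$ be the last record not exceeding $s$. Then $\beta_j\le(r'/j)^{19/20}\beta_{r'}$ for all $1\le j\le s$, and so $U(s)\le C(s/r')^{1/20}U(r')$. Together with (\ref{iter}), this gives
\begin{equation}\label{between}
\Psi(s)\le C(s/r')^{3/20}\Psi(r').
\end{equation}

Fix a large number $X$; the constants below do not depend on it. We claim that for each sufficiently large record $r$ there is an $s$, tending to infinity with $r$, such that
\begin{equation}\label{step}
r/s\ge cX^{1/3}\qquad\text{and}\qquad\Psi(r)\le(r/s)^{1/5}\Psi(s).
\end{equation}

First suppose that $\tau(r)\le Xr/\beta_r$, and take $s=\lfloor r/X^{10}\rfloor$. By Proposition \ref{valley},
\[
\Psi(r)\le C\tau(r)\beta_r^2\le CXr\beta_r\le CX\Psi(s).
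\]
Since $(r/s)^{1/5}\ge X^2$, we have (\ref{step}).

Next suppose that $\tau(r)>Xr/\beta_r$, and take $s$ as in Proposition \ref{insert}. By (\ref{iter}),
\[
X<\tau(r)/\tau(s)\le C(r/s)^3.
\]
So $r/s\ge cX^{1/3}\ge4$, and the proposition gives $\Psi(r)\le C\Psi(s)$. Again we have (\ref{step}).

Combining (\ref{step}) and (\ref{between}), we find for each sufficiently large record $r$ an earlier record $r'$ with $r/r'\ge cX^{1/3}$ and
\[
\Psi(r)\le C(r/r')^{1/5}\Psi(r')\le(r/r')^{1/4}\Psi(r'),
\]
provided that $X$ was chosen large enough. By induction, $r^{-1/4}\Psi(r)$ is bounded along the records. This contradiction shows that $\A$ is almost surely connected. \eop

\noindent\textbf{Proof of Corollary \ref{cor}.}
The vertices visited by a loop-contracting random walk are those of a branch. Two independent branches from $x$ and $y$ are disjoint with the same probability as $\Gamma_x$ and $\Gamma_y$, which is zero by Theorem \ref{main}.

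If two independent branches have only finitely many common vertices, then they become disjoint after finite initial segments are removed. There are countably many choices for these segments. For each choice, (\ref{markov}) bounds the probability by a multiple of the probability that two independent branches from their ends are disjoint, which is zero. \eop

\end{document}
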